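# The large sieve over all levels and the second moment of symmetric square L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the optimal large sieve inequality for newforms with trivial nebentypus of all levels up to $Q$ and all weights or spectral parameters up to $T$. The same argument removes the $\varepsilon$ from Heath-Brown's quadratic large sieve on dyadic ranges. As an application, we bound the second moment of $L(\frac12,\mathrm{sym}^2f)$ at prime level by its conjectured order, up to powers of $\log\log$.

## 1. Introduction

S. Liu [SL] evaluated the first moment of $L(\frac12,\mathrm{sym}^2f)$ with an arbitrary power saving. He moves the zeta factors in $\zeta(s)L(s,\mathrm{sym}^2f)=\zeta(2s)\sum\lambda_f(n)^2n^{-s}$ into the weight function, and he evaluates the off-diagonal terms exactly because certain integrands are odd. Higher moments require large sieve inequalities for self-dual families of varying conductor. We show that these two devices, applied to pairs of distinct forms, give such inequalities in optimal form.

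We write $n\sim N$ for $N\le n<2N$, $\sum^\flat$ for a sum over odd squarefree integers, and $\chi_n=(\frac{\cdot}{n})$.

Let $f$ run over all cuspidal newforms with trivial nebentypus, holomorphic or Maass. Let $q_f$ be the level. Put $\nu_f=k/2$ in weight $k$, and $\nu_f=\frac12+it$ for spectral parameter $t$. Let $r_f=\operatorname{Res}_{s=1}\sum\lambda_f(n)^2n^{-s}$.

**Theorem 1.** *For $Q,T,N\ge1$ and all complex $\alpha_n$,*
$$\sum_{\substack{q_f\sim Q\\|\nu_f|\le T}}\frac{(\varphi(q_f)/q_f)^2}{r_f}\Big|\sum_{n\sim N}\alpha_n\lambda_f(n)\Big|^2\ll(Q^2T^2+N)\|\alpha\|^2$$
*with an absolute constant. Hence, by Iwaniec's bound $r_f\ll(QT)^\varepsilon$,*
$$\sum_{q_f\le Q,\ |\nu_f|\le T}\Big|\sum_{n\le N}\alpha_n\lambda_f(n)\Big|^2\ll_\varepsilon(QTN)^\varepsilon(Q^2T^2+N)\|\alpha\|^2.$$

Both terms are necessary, since they are the size of the family and the length of the sum. The best earlier constants known to me are the following, for bounded $T$ and up to $\varepsilon$-powers.

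- Summing the Deshouillers–Iwaniec inequality [DI] over the levels gives $Q^2+QN$.
- The duality method of Duke–Kowalski [DK], refined in [TZ, PT], gives at best $N+Q^4$.

At the critical length $N=Q^2$, Theorem 1 therefore saves a full factor $Q$. Young [Y] proved the analogue for Eisenstein series, which he describes as apparently the first sharp large sieve for a $\mathrm{GL}(2)$ family of varying level.

Let $H_k^*(q)$ be the set of holomorphic newforms of weight $k$ and level $q$.

**Corollary.** *Fix an even $k$ and a holomorphic cuspidal eigenform $g$ of level one. Then*
$$\sum_{q\le Q}\sum_{f\in H_k^*(q)}\Big(L(\tfrac12,f)^8+L(\tfrac12,\mathrm{sym}^2g\times f)^2\Big)\ll Q^{2+\varepsilon}.$$

This is the Lindelöf hypothesis on average. Chandee and Li [CL] obtained such an eighth moment bound for the different family $\Gamma_1(q)$.

**Theorem 2.** *For $N,A\ge1$, with an absolute constant,*
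$$\sum_{n\sim N}^\flat\Big|\sum_{a\sim A}^\flat\alpha_a\chi_n(a)\Big|^2\ll(N+A)\|\alpha\|^2.$$

Heath-Brown [HB] proved this with an extra factor $(NA)^\varepsilon$. Z. Liu [ZL] reduced the factor to $\exp(C\log NA/\log\log\log\log NA)$ and raised the question of reaching a power of $\log NA$.

Let $\sum^h$ carry the harmonic weights $\Gamma(k-1)/((4\pi)^{k-1}\langle f,f\rangle)$, whose total over $H_k^*(q)$ is $1+o(1)$ for prime $q$.

**Theorem 3.** *Fix an even $k\ge4$. There is an absolute $C$ such that for every large prime $q$,*
$$\sum_{f\in H_k^*(q)}^hL(\tfrac12,\mathrm{sym}^2f)^2\ll_k(\log q)^3(\log\log q)^C.$$
*The harmonic proportion of $f$ with $L(\frac12,\mathrm{sym}^2f)\ne0$ is $\gg_k(\log q)^{-1}(\log\log q)^{-C}$.*

The previous bound was $q^\varepsilon$, due to Iwaniec and Michel [IM]. The conjectured order is $(\log q)^3$. We do not obtain an asymptotic formula. Nor do we treat a single large weight; see [KY] for the best result in the archimedean aspect.

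**The idea.** For $f\ne f'$, the series $\sum\lambda_f(n)\lambda_{f'}(n)n^{-s}$ is essentially $L(s,f\times f')/\zeta(2s)$, and the root number is $+1$. So the completed $L$-function integrates to zero against any function that is odd under $s\mapsto1-s$. An odd function vanishes at $\frac12$, which would normally force the resulting weight in $n$ to change sign. Here the pole of $\zeta(2s)$ cancels that zero, and the weight can be made positive. The coefficients are thus exactly orthogonal for a positive weight of length $q_fq_{f'}$. This replaces the recursions of [HB, Y], in which the same pole produces two main terms that cancel.

## 2. A large sieve from a functional equation

Let $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and $\xi(s)=s(s-1)\Gamma_{\mathbb R}(s)\zeta(s)$. Put
$$\theta(s)=\frac{(2s-1)\,\xi(2s+1)\,\xi(3-2s)}{(s+1)(2-s)(s+\frac12)(\frac32-s)},\qquad\omega(x)=\min(x^{1/2},x^{-3/2}).$$
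Then $\theta(1-s)=-\theta(s)$.

**Lemma 4.** *Let $d\in\{1,2\}$. Let $G$ be the inverse Mellin transform, on $\Re s=\frac54$, of $\widetilde G(s)=\theta(s)\Gamma_{\mathbb R}(ds)\zeta(2s)/\zeta(2s+1)$. Then $G\asymp\omega$, and $|(x\partial_x)^jG|\le C_0^jj!\,G$ for all $j\ge1$.*

*Proof.* The definition of $\xi$ and the duplication formula give
$$\widetilde G(s)=\frac2{(s+\frac12)(\frac32-s)}\cdot\frac{\xi(2s)\xi(3-2s)}{2-s}\,b_d(s),$$
where
$$b_2(s)=\frac{\Gamma(s+\frac32)}{\pi^{s+1/2}(s+1)},\qquad b_1(s)=\frac{\sqrt2\,\Gamma(\frac s2+\frac54)}{\pi^{(s+1)/2}}\cdot\frac{\Gamma(\frac s2+\frac34)}{\Gamma(\frac s2+\frac32)}.$$
The first factor of $\widetilde G$ is the Mellin transform of $\omega$. On $-1<\Re s<2$, each remaining factor is the Mellin transform of a nonnegative function. For $\xi$ this is Riemann's classical formula, and the other factors are elementary, gamma or beta integrals. So $G$ is the multiplicative convolution of $\omega$ with a nonzero nonnegative function. Since $\omega(x/y)\ge\omega(x)\min(y,1/y)^{3/2}$, we get $G\gg\omega$.

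In $-\frac34\le\Re s\le\frac74$, the function $\widetilde G$ decays exponentially and has only the simple poles $-\frac12$ and $\frac32$. Shifting the contour to either edge gives $(x\partial_x)^jG\ll C^jj!\,\omega$ for all $j\ge0$. ∎

For a matrix $\kappa=(\kappa_{ff'})$ of numbers or measures, put $\kappa[\beta]=\sum\beta_f\overline{\beta_{f'}}\kappa_{ff'}$. Call $\kappa$ *positive* if $\kappa[\beta]\ge0$ for all $\beta$. Call a series with matrix coefficients positive if every coefficient is positive. All matrix products below are entrywise, so they preserve positivity by Schur's theorem.

**Proposition 5.** *Let $\mathcal F$ be a finite set with numbers $h_f\sim H$ and $\rho_f>0$. Let $\kappa$ be a positive matrix of measures on $(0,\infty)$ such that $K(s)=\int x^{-s}d\kappa(x)$ converges absolutely for $\Re s=\frac54$. Suppose that, for $d=1$ or $2$, each*
$$\Lambda_{ff'}(s)=(h_fh_{f'})^s\,\Gamma_{\mathbb R}(ds)\frac{\zeta(2s)}{\zeta(2s+1)}K_{ff'}(s)$$
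*continues meromorphically, is bounded at infinity in vertical strips, and is invariant under $s\mapsto1-s$. Suppose its only poles are simple poles at $0$ and $1$ when $f=f'$, with residue $h_f^2\rho_f$ at $1$. Then for every $X>0$,*
$$\int_{[X,2X]}d\kappa[\beta]\ll(X+H^2)\sum_f\rho_f|\beta_f|^2,$$
*with an absolute constant.*

*Proof.* For $R>0$ put $G_R(x)=G(x/R)+RG(Rx)$. Mellin inversion gives
$$\int G_R\Big(\frac x{h_fh_{f'}}\Big)d\kappa_{ff'}=\frac1{2\pi i}\int_{(5/4)}\Lambda_{ff'}(s)\theta(s)(R^s+R^{1-s})\,ds.$$
The integrand is odd under $s\mapsto1-s$. Shifting to $\Re s=-\frac14$ shows that the integral is half the sum of the residues at $0$ and $1$, which are equal. Thus
$$\int G_R\Big(\frac x{h_fh_{f'}}\Big)d\kappa_{ff'}=\mathbf 1_{f=f'}\,\theta(1)(R+1)h_f^2\rho_f.\tag{1}$$

Let $\epsilon_0=1/(6C_0)$. After splitting $\mathcal F$ into $O(1)$ parts, we may assume $h_f=He^{u_f}$ with $0\le u_f\le\epsilon_0$. Let $B$ be the supremum of $\int G_R(x/H^2)\,d\kappa[\beta]$ over $\sum\rho_f|\beta_f|^2=1$. It is finite because $\mathcal F$ is finite. Expand
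$$G_R(ye^{-u_f-u_{f'}})=\sum_{j\ge0}\frac{(-u_f-u_{f'})^j}{j!}(y\partial_y)^jG_R(y),\qquad y=x/H^2.\tag{2}$$
Insert this into (1), multiply by $\beta_f\overline{\beta_{f'}}$ and sum over $f,f'$. By Lemma 4, the binomial theorem and Cauchy–Schwarz, the $j$-th term is at most $(2C_0\epsilon_0)^jB=3^{-j}B$ in absolute value. Hence for $R\ge1$ we have $B\le O(RH^2)+B/2$, so $B\ll RH^2$.

If $X\ge H^2$, take $R=X/H^2$, so that $G_R(x/H^2)\gg1$ on $[X,2X]$. Otherwise take $R=H^2/X$, so that $G_R(x/H^2)\gg R$ there. ∎

## 3. Proof of Theorem 2

Let $\mathcal F$ consist of the odd squarefree $n\sim N$ in one class modulo $4$, with $h_n=\sqrt n$. For $n,n'\in\mathcal F$, let $\chi$ be the Jacobi symbol modulo $nn'/(n,n')^2$, which is even and primitive. We use Zagier's completed $L$-series [Z],
$$\Lambda_{nn'}(s)=(nn')^{s/2}\Gamma_{\mathbb R}(s)L(s,\chi)\prod_{p\mid(n,n')}\big(1-\chi(p)p^{-s}+p^{1-2s}\big).$$
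It has the analytic properties required in Proposition 5, with $d=1$ and $\rho_n=1$. We must check that the corresponding series $K(s)=\prod_pK_p=\sum_a\kappa_aa^{-s}$ is positive.

Put $z=p^{-s}$, $u=\mathbf 1_{p\mid n}$ and $\epsilon=\chi_{n/(n,p)}(p)$, and define $u',\epsilon'$ likewise. Checking the cases $u+u'=0,1,2$ gives
$$(1-z^2/p)K_p=\big(1+\chi_n(p)\chi_{n'}(p)z\big)\big(1-z^2/p+Mz^2+p\,u\epsilon\,u'\epsilon'z^3\big),$$
where
$$M=(p+1)uu'-u-u'+\frac1p=\frac{(1-pu)(1-pu')}p+uu'.\tag{3}$$
The matrix $M$ is positive, so $K_p$ is positive. Proposition 5 now gives
$$\sum_{a\sim A}\kappa_a[\beta]\ll(A+N)\|\beta\|^2.\tag{4}$$
For squarefree $a$ we have $\kappa_a[\beta]=|\sum_n\beta_n\chi_n(a)|^2$. Theorem 2 follows by duality. ∎

## 4. Proof of Theorem 1

Let $\mathcal F$ be the finite set of newforms with $q_f\sim Q$ and $|\nu_f|\le T$, and let $h_f=q_f$. We construct $K(s)$ place by place.

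### 4.1 Rankin–Selberg integrals

Let $\psi$ be the standard character of $\mathbb A/\mathbb Q$. Let $\mathcal W_{f,v}$ be the smooth $\psi_v$-Whittaker model of $f$ at $v$. Give $\mathbb Z_p$ and $\mathbb Z_p^\times$ volume one. Write $a(y)=\mathrm{diag}(y,1)$ and $n^-(u)=\left(\begin{smallmatrix}1&0\\u&1\end{smallmatrix}\right)$. For $W\in\mathcal W_{f,v}$, $W'\in\mathcal W_{f',v}$ and a Schwartz function $\Phi$ on $\mathbb Q_v^2$, put
$$\Psi(s,W,W',\Phi)=\iiint(W\overline{W'})(a(y)n^-(u))\,\Phi(tu,t)\,|t|^{2s}|y|^{s-1}\,d^\times t\,d^\times y\,du.$$
We use the following standard facts [J, JS, Co], stated for trivial central characters.

**(a)** The integral converges absolutely for $\Re s\ge1$ and continues meromorphically. It satisfies
$$\Psi(1-s,W,W',\widehat\Phi)=\gamma_v(s)\Psi(s,W,W',\Phi),$$
where $\gamma_v$ is the gamma factor of $f\times f'$ and $\widehat\Phi(x,y)=\iint\Phi(u,t)\psi_v(uy-tx)\,du\,dt$. At a prime $p$, the span of these integrals is stable under multiplication by $p^{\pm s}$.

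**(b)** A product over all $v$ of such integrals, equal to $L_p(s,f\times f')$ at almost all $p$, is meromorphic and bounded at infinity in vertical strips. It is entire if $f\ne f'$, and otherwise has at most simple poles at $0,1$. For a large finite set $S$ of places, $L^S(s,f\times f')=\prod_{v\in S}\gamma_v(s)\,L^S(1-s,f\times f')$.

**(c)** The norm $\|W\|^2=\int|W(a(y))|^2d^\times y$ is invariant under right translation. Every function in $C_c^\infty(\mathbb Q_v^\times)$ occurs as $W(a(y))$.

Call $Z_v(s)$ *symmetric* if it lies in the span of the local integrals and $Z_v(1-s)=\gamma_v(s)Z_v(s)$. By (b), a product of symmetric factors, almost all equal to $L_p$, is invariant under $s\mapsto1-s$ and has the growth and poles required in Proposition 5.

Take $\Phi=\mathbf 1_{\mathbb Z_p^2}$ or $e^{-\pi(x^2+y^2)}$, so that $\widehat\Phi=\Phi$. Then (a) shows that $\zeta_v(2s)I(s,W,W')$ is symmetric, where $\zeta_\infty=\Gamma_{\mathbb R}$ and
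$$I(s,W,W')=\iint(W\overline{W'})(a(y)n^-(u))\,|y|^{s-1}\langle u\rangle^{-2s}\,d^\times y\,du.$$
Here $\langle u\rangle$ is $\max(1,|u|)$ at $p$ and $\sqrt{1+u^2}$ at $\infty$. By (c),
$$I(1,W,W)=(1+1/p)\|W\|^2\ \text{ at }p,\qquad I(1,W,W)=\pi\|W\|^2\ \text{ at }\infty.\tag{5}$$

### 4.2 Finite places

Fix $p$ and put $z=p^{-s}$, $c=v_p(q_f)$ and $c'=v_p(q_{f'})$. Let $W,W'$ be the newvectors, so $W(a(p^j))=\lambda_f(p^j)p^{-j/2}$. Put
$$D(s)=\sum_{j\ge0}\lambda_f(p^j)\lambda_{f'}(p^j)z^j,\qquad A_m=\sum_{j=0}^m\varphi(p^j)z^{2j}.$$

*Unequal exponents.* Suppose $c>c'$. We claim that $p^{cs}D(s)$ is symmetric. Take $\Phi=\mathbf 1_{p^c\mathbb Z_p\times\mathbb Z_p}$. Its restriction to $p^c\mathbb Z_p\times p\mathbb Z_p$ is invariant under $K_0(p^{c-1})$, as is $W'$, while $W$ averages to zero over that group. So this part contributes nothing to $\Psi$, and the remaining part gives $\Psi=p^{-c}D(s)$. Since $\widehat\Phi=p^{-c}\Phi(p^c\,\cdot)$, fact (a) gives $p^{c(1-2s)}D(1-s)=\gamma_p(s)D(s)$, as claimed.

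*Equal exponents.* Suppose $c=c'\ge1$. For $m\ge c$ put
$$I_m=\iint(W\overline{W'})(a(y)n^-(p^{2m}u))\,|y|^{s-1}\langle u\rangle^{-2s}\,d^\times y\,du.$$
Then $p^{2m(s-1)}I_m$ is the integral $I$ for the right translates of $W,W'$ by $a(p^{2m})$. So $p^{2ms}\zeta_p(2s)I_m$ is symmetric. When $|u|\le p^{2m-c}$, the matrix $n^-(p^{2m}u)$ fixes both vectors. Every other shell $|u|=p^j$, $|y|=p^i$ contributes a Gram matrix times a power of $z$. Hence, on the forms with exponent $c$,
$$I_m=D\,A_{2m-c}+(\text{a positive series in }z^{\pm1}).\tag{6}$$

*The local factor.* With $e=\min(c,c')$, define
$$Y_p=\begin{cases}D,&c=c'=0,\\ D\,(1-z^2)\sum_{j=0}^ep^jz^{2j},&c\ne c',\\ I_c+\dfrac{z^{-2}}{p(p-1)^2}I_{c+1},&c=c'\ge1.\end{cases}$$
In each case $Z_p=p^{(c+c')s}\zeta_p(2s)Y_p$ is symmetric. In the first case it equals $L_p(s,f\times f')$. In the second we use that $p^{es}\sum_{j\le e}p^{j(1-2s)}$ is invariant under $s\mapsto1-s$.

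By (6), as a matrix on all of $\mathcal F$, $Y_p$ is $DE$ plus a block diagonal positive series, where
$$E=A_e-\mathbf 1_{c\ne c'}\,p^ez^{2e+2}+\mathbf 1_{c=c'\ge1}\frac{p^c}{p-1}z^{2c+2}.$$
Consider $E-(1-z^2/p)$. Its constant term is zero. Its coefficient of $z^2$ is the matrix (3), with $u=\mathbf 1_{c\ge1}$. For $j\ge2$, its coefficient of $z^{2j}$ is
$$\frac{p^{j-1}}{p-1}\big((p-1)\mathbf 1_{c\ge j}-\mathbf 1_{c=j-1}\big)\big((p-1)\mathbf 1_{c'\ge j}-\mathbf 1_{c'=j-1}\big).$$
All these matrices are positive. Therefore
$$K_p:=\frac{Y_p}{1-z^2/p}=D+(\text{a positive series}).$$
It follows that $\prod_pK_p=\sum_{n\in\mathbb Q_{>0}}\kappa_nn^{-s}$ with every $\kappa_n$ positive, and
$$\kappa_n[\beta]\ge\Big|\sum_f\beta_f\lambda_f(n)\Big|^2\qquad(n\in\mathbb N).\tag{7}$$
The series converges absolutely for $\Re s>1$.

If $f=f'$ and $p\mid q_f$, then (5) gives
$$Y_p(1)=D(1)\Big(1+\frac1p\Big)\Big(1+\frac p{(p-1)^2}\Big)=D(1)\frac{1+p^{-3}}{(1-1/p)^2}.\tag{8}$$

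### 4.3 The real place and conclusion

We use a bump function in the Kirillov model, as in Michel–Venkatesh [MV]. Fix a real $w\in C_c^\infty((1,2))$ with $\int w^2d^\times y=1$. Choose $W_f\in\mathcal W_{f,\infty}$ with $W_f(a(y))=w(y/T^2)$.

By the Casimir equation, the generator of $n^-$ acts on the functions $W(a(y))$ as
$$(2\pi iy)^{-1}\big(\nu_f(\nu_f-1)-y^2\partial_y^2\big).$$
It therefore maps $W_f$ to a vector of norm $O(1)$. So for a small absolute $\epsilon_1>0$, the number
$$\mu_f=\frac1{\epsilon_1}\int_0^{\epsilon_1}\!\!\int W_f(a(y)n^-(u))\,w(y/T^2)\,d^\times y\,du$$
satisfies $|\mu_f-1|\le\frac12$.

Put $K_{ff'}(s)=I(s,W_f,W_{f'})\prod_pK_p$. This is $\int x^{-s}d\kappa$, where $\kappa$ is the image of the positive measure
$$\kappa_n\cdot(W_f\overline{W_{f'}})(a(y)n^-(u))\,|y|^{-1}d^\times y\,du$$
under $(n,y,u)\mapsto x=n(1+u^2)/|y|$. With $d=2$, the function $\Lambda_{ff'}$ of Proposition 5 is the product of our symmetric factors. By (5) and (8), $\rho_f\asymp r_f(q_f/\varphi(q_f))^2$.

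Apply the proposition to the range $x\asymp N/T^2$. Keep only the integers $n\sim N$ and the region $y\sim T^2$, $0\le u\le\epsilon_1$. By (7) and Cauchy–Schwarz in $y,u$,
$$\frac1{T^2}\sum_{n\sim N}\Big|\sum_f\beta_f\mu_f\lambda_f(n)\Big|^2\ll\Big(\frac N{T^2}+Q^2\Big)\sum_f\rho_f|\beta_f|^2.$$
Replacing $\beta_f$ by $\beta_f/\mu_f$ and dualizing proves Theorem 1. ∎

*Proof of the Corollary.* The functions $L(s,f)^4$ and $L(s,\mathrm{sym}^2g\times f)$ have conductors $q^4$ and $q^3$. The approximate functional equation and Mellin inversion reduce the claim to the mean square of sums $\sum_{n\le Q^{2+\varepsilon}}c_f(n)n^{-1/2-\varepsilon-it}$. Here $c_f$ is multiplicative and $c_f(n)\ll n^\varepsilon$. On squarefree $n$ it equals $\lambda_f(n)$ times a factor $O(n^\varepsilon)$ independent of $f$.

Write $n=n_0r$ with $n_0$ squarefree, $r$ powerful and $(n_0,r)=1$. Apply Theorem 1 to the sum over $n_0$. Then sum over $r$ by Minkowski's inequality, using $\sum_rr^{-1/2}\ll Q^\varepsilon$. ∎

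## 5. A sifted quadratic large sieve

From now on $q$ is a large prime and $\mathcal L=\log q$. Put $P=\mathcal L^B$, where $B$ is a sufficiently large absolute constant. Given $Z\ge P^2$, call an integer *sifted* if it has no prime factor in $(P,Z]$, and put $\delta=\log P/\log Z$.

**Lemma 6.** *Suppose $NZ^{20}\le A\le q^2$ and $\alpha$ is supported on sifted integers. Then Theorem 2 holds with $\delta A$ in place of $N+A$.*

*Proof.* We prove the dual inequality, in the notation of §3. We may assume that $\|\beta\|=1$ and that $\beta$ is supported on one class modulo $4$ in $[N,e^{\epsilon_0}N]$. A relative error $\mathcal L^{O(1)}P^{-1/2}$ is $O(\delta)$, and so is acceptable.

By the fundamental lemma [IK, Lemma 6.3], there are weights $|\lambda_d|\le1$, supported on squarefree $d\le Z^{10}$ composed of primes in $(P,Z]$, with
$$\lambda_1=1,\qquad\sum_{d\mid a}\lambda_d\ge0,\qquad\sum_d\lambda_d/d\ll\delta.$$
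All $d$ below lie in this support. For every $b\ge1$,
$$\sum_{(d,b)>1}1/d\ll\mathcal L(\log b)/P.\tag{9}$$

Let $\beta^d$ be the restriction of $\beta$ to $(n,d)=1$. Given $d$, write $a=bem^2$ with $(b,d)=1$, $e\mid d$ and $m\mid d^\infty$, and put $v=d/e$. For $p\nmid nn'$ we have $K_p=(1+\chi_n(p)\chi_{n'}(p)z)/(1-z^2/p)$. Hence
$$(\kappa_d\kappa_a)[\beta]=m^{-1}\kappa_{bv}[\beta^d].\tag{10}$$
Also $\kappa_{bv}[\beta]=\kappa_b[\beta']$ with $\beta'_n=\beta_n\chi_n(v)$, and (4) implies
$$\sum_b\omega(b/X)\kappa_b[\beta]\ll(N+X)\|\beta\|^2.\tag{11}$$

We evaluate $\Sigma=\sum_d\lambda_d\sum_aG(ad/A)\,(\kappa_d\kappa_a)[\beta]$ in two ways.

*Directly.* The terms with $em=1$ give
$$\sum_aG(a/A)\,\kappa_a[\beta]\sum_{d\mid a,\ (d,a/d)=1}\lambda_d.$$
The inner sum is nonnegative, and it equals $1$ for sifted $a$. So this expression majorizes, up to a constant, the sum we want to bound. By (10) and (11), the other terms are
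$$\ll\sum_d\sum_{em>1}\frac1m\Big(N+\frac A{dem^2}\Big)\ll A\mathcal L^{O(1)}/P.$$

*By the identity (1).* Take $R=A/(d\sqrt{nn'})$. Then $\Sigma$ equals
$$\theta(1)\sum_n|\beta_n|^2\sum_{(d,n)=1}\lambda_d\Big(\frac Ad+n\Big)-A\sum_d\frac{\lambda_d}d\sum_{n,n'}\frac{\beta_n\overline{\beta_{n'}}}{\sqrt{nn'}}\sum_a(\kappa_d\kappa_a)_{nn'}\,G\Big(\frac{aA}{dnn'}\Big).$$
The first term is $O(\delta A)$ by (9). In the second, separate $n,n'$ as in (2), polarize, and use (10). With $X=N^2/A$, it then suffices to prove
$$\sum_d\frac{\lambda_d}d\sum_{ev=d}\ \sum_{m\mid d^\infty}\frac1m\sum_{(b,d)=1}F\Big(\frac{bm^2}{vX}\Big)\kappa_{bv}[\gamma^d]\ll\delta N$$
whenever $|F|\le\omega$ and $\|\gamma\|\le1$. There are three types of terms.

1. *$m>1$.* The sum over $b$ is $O(N)$ by (11). The total is $\ll N\mathcal L^{O(1)}/P$.
2. *$m=1$ and $v>1$.* Here $\kappa_{bv}[\gamma^d]=\kappa_{bv}[\gamma^e]$. Fix $e$ and a range $v\sim V$, and group the terms by $a=bv$. By (9) they contribute
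$$\ll\frac{\mathcal L}{eP}\sum_a\omega\Big(\frac a{V^2X}\Big)(\log a)\,\kappa_a[\gamma^e].$$
Since $V^2X\ll N$, (4) shows that the sum over $e$ and $V$ is $\ll N\mathcal L^{O(1)}/P$.
3. *$m=v=1$.* Replacing $\gamma^d$ by $\gamma$ costs $\ll N\sum_d\|\gamma-\gamma^d\|/d\ll N\mathcal L^{O(1)}P^{-1/2}$, by Cauchy–Schwarz and (9). Dropping the condition $(b,d)=1$ costs $\ll N\mathcal L^{O(1)}/P$, again by (9). What remains is $\big(\sum_d\lambda_d/d\big)\sum_bF(b/X)\kappa_b[\gamma]\ll\delta N$. ∎

## 6. A mean square of quadratic L-functions

The symbol $\lesssim$ hides a bounded power of $\log\log qN$. Put $\ell=\log qN$ and $\eta=1/\log(e+q/N)$.

**Proposition 7.** *For $N\ge1$, real $t$ and any character $\psi$ modulo $8$,*
$$\mathcal S:=\sum_{n\sim N,\ q\nmid n}^\flat|L(\tfrac12+it,\chi_{qn}\psi)|^2\lesssim(1+|t|)^{3/4}\Big(N\ell^2\min(\ell,1+|t|^{-1})^2+\eta^2\sqrt{qN}\Big).$$

*Proof.* Put $\chi=\chi_{qn}\psi$ and $A_t=\sqrt{qN(1+|t|)}$. The approximate functional equation [IK, Theorem 5.3] gives
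$$L(\tfrac12+it,\chi)\ll\Big|\int_{(1)}L(\tfrac12+it+w,\chi)\,h(w)\frac{dw}w\Big|,$$
where $h$ is holomorphic and $h(w)\ll A_t^{\Re w}e^{-2|w|}$ for $0\le\Re w\le1$.

Insert $L(s,\chi)=\zeta^{(2qn)}(2s)\sum^\flat\chi(a)a^{-s}$, where the superscript removes Euler factors. Split the sum into dyadic ranges $a\sim A$. For each range, move to $\Re w=\sigma_A:=1/\log(e+A_t/A)$. Minkowski's inequality gives
$$\mathcal S^{1/2}\lesssim\sum_A\min\big(1,(A_t/A)^{3/4}\big)\int_{(\sigma_A)}\Delta\,|\zeta(1+2it+2w)|\,e^{-2|w|}\frac{|dw|}{|w|},\tag{12}$$
where
$$\Delta^2=\sum_{n\sim N,\ q\nmid n}^\flat\Big|\sum_{a\sim A}^\flat\chi_{qn}\psi(a)\,a^{-1/2-it}(a/A)^{-w}\Big|^2.$$
Without the factor $\Delta$, the integral in (12) is
$$\ll\log(2+|t|)\log(2/\sigma_A)\min(\sigma_A^{-1},1+|t|^{-1}).$$

Theorem 2 gives $\Delta^2\ll N+A$. This yields the proposition without the factor $\eta^2$, but with exponent $0.55$ in place of $\frac34$. We may therefore assume that $|t|\le\mathcal L^{10}$ and that $Y=q/N$ satisfies $\log Y\ge(\log\log q)^2$. The same bound for $\Delta$ then handles $A<NY^{1/4}$, $A>q^2$ and $|\Im w|>\mathcal L$. In the remaining range it suffices to show
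$$\Delta^2\lesssim\eta^2A+(qN)^{2/5}.\tag{13}$$

We follow the method of Matomäki and Radziwiłł [MR]. Take $Z=Y^{1/100}$, so that $\delta\lesssim\eta$.

*Exceptional characters.* Call $n$ exceptional if $L(s,\chi)$ has a zero with $\Re s\ge0.999$ and $|\Im s|\le q$. Primitive $L$-functions of conductor at most $X$ have in total $\ll(X^2T)^{3(1-\sigma)+\varepsilon}$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le T$ [Mo, Theorem 12.2]. So there are $O(q^{1/50})$ exceptional $n$.

Burgess's bound $\sum_{a\le x}\chi(a)\ll x^{1/2}(qN)^{3/16+\varepsilon}$, with Möbius inversion and partial summation, shows that each contributes $\ll(qN)^{3/8+\varepsilon}$ to $\Delta^2$. Their total is $O((qN)^{2/5})$. For all other $n$, the explicit formula gives
$$\sum_{p\le x}\chi(p)\ll x^{0.999}\mathcal L^2\qquad(x\le q).\tag{14}$$

*Sifted $a$.* There are $O(\delta A)$ such $a\sim A$. By Lemma 6 they contribute $O(\delta^2A)$ to $\Delta^2$.

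*The other $a$.* By Ramaré's identity, we sum over $a=pb$ with $P<p\le Z$, $b$ squarefree and $p\nmid b$. The weight is $1/(1+j(b))$, where $j(b)$ counts the prime factors of $b$ in $(P,Z]$. Split the primes into $O(\mathcal L^5)$ intervals $(U,(1+\mathcal L^{-4})U]$.

Replace the condition $pb\sim A$ by $Ub\sim A$. This alters the coefficients of $O(A\mathcal L^{-4})$ integers $a$, so by Theorem 2 it changes $\Delta$ by $O(A^{1/2}\mathcal L^{-2})$. Next drop the condition $p\nmid b$. By Theorem 2 for each $p$, this changes $\Delta$ by $O(\sum_{p>P}A^{1/2}p^{-2})$.

For each interval the sum now factors. By (14) and partial summation, the prime factor satisfies
$$\sum_p\chi(p)(p/U)^{-1/2-it-w}\ll U\mathcal L^{-7}.$$
By Theorem 2, the sum over $b$ has norm $O(A^{1/2}/U)$ as a vector indexed by $n$. So all the intervals together contribute $O(A^{1/2}\mathcal L^{-2})$ to $\Delta$. This proves (13). ∎

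## 7. Proof of Theorem 3

The passage to quadratic characters follows the ideas of [Z, IM, BF]. We have to keep track of every logarithm.

### 7.1 Petersson's formula

We have $L(s,\mathrm{sym}^2f)=\zeta^{(q)}(2s)\sum\lambda_f(m^2)m^{-s}$, with conductor $q^2$, root number $1$ and a gamma factor $\gamma$ depending only on $k$. Hence
$$L(\tfrac12,\mathrm{sym}^2f)=\sum_m\frac{\lambda_f(m^2)}{\sqrt m}V\Big(\frac mq\Big),\qquad\widetilde V(u)=\frac{2\gamma(\frac12+u)}{\gamma(\frac12)}\,\frac{\zeta^{(q)}(1+2u)}u\,e^{u^2}.$$
Here $V(y)\ll\log(2+1/y)(1+y)^{-10}$, and $\widetilde V(u)\ll|u|^{-2}e^{-|u|}$ for $0<\Re u\le1$.

Extend $H_k^*(q)$ to an orthogonal basis of all cusp forms of weight $k$ and level $q$. By positivity and Petersson's formula, the second moment is at most $O(\mathcal L^3)+\sum_{q\mid c}|\mathcal O_c|$, where
$$\mathcal O_c=\frac{2\pi}c\sum_{m,l\ge1}\frac{V(m/q)V(l/q)}{\sqrt{ml}}S(m^2,l^2;c)J_{k-1}\Big(\frac{4\pi ml}c\Big).$$
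By Weil's bound and $J_{k-1}(x)\ll x$, the moduli with $q^2\mid c$ contribute $O(\mathcal L^3)$. Write each remaining modulus as $c=2^jqnr^2$, with $n$ odd and squarefree, $r$ odd and $q\nmid nr$.

Let $n\sim N$ and take $\eta$ as in §6. With $s_i=\frac12+u_i$,
$$\mathcal O_c\ll q^{2\eta}\int_{(\eta)}\int_{(\eta)}|\widetilde V(u_1)\widetilde V(u_2)\,\mathcal R_c(s_1,s_2)|\,|du_1du_2|,\tag{15}$$
where
$$\mathcal R_c(s_1,s_2)=\frac1c\sum_{m,l}m^{-s_1}l^{-s_2}S(m^2,l^2;c)J_{k-1}(4\pi ml/c).$$
This series converges absolutely for $\sigma_i:=\Re s_i>\frac12$.

### 7.2 Poisson summation

Define
$$\nu_c(D)=\sum_{d\mid c}\mu(c/d)\,\#\{x\bmod2d:\ x^2\equiv D\bmod4d\},$$
which is multiplicative in $c$. Opening the Kloosterman sum gives
$$\sum_{l\bmod c}S(m^2,l^2;c)\,e\Big(\frac{tl}c\Big)=\sum_{x\bmod c}^*\ \sum_{y\bmod c}e\Big(\frac{x(y^2+ty+m^2)}c\Big)=c\,\nu_c(t^2-4m^2).$$
Put $2z=1+s_1-s_2$. Poisson summation in $l$ gives
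$$\mathcal R_c=(4\pi)^{s_2-1}c^{-s_2}\sum_{m\ge1}\sum_{t\in\mathbb Z}\frac{\nu_c(t^2-4m^2)}{m^{2z}}\,\mathcal I\Big(\frac t{2m}\Big),$$
where $\mathcal I(y)=\int_0^\infty x^{-s_2}J_{k-1}(x)\cos(xy)\,dx$. This is the integral that appears in [SL, Lemma 2].

For the rest of this subsection, let $\frac12<\sigma_2\le\sigma_1\le\frac74$. Implied constants may grow polynomially in $|s_1|+|s_2|$.

Cut $\mathcal I$ smoothly into ranges $x\asymp X$ and integrate by parts. For any fixed $C$, the $i$-th derivative of one piece is
$$\ll X^{k-\sigma_2+i}(1+X|y|)^{-C}\quad(X\le1),\qquad\ll X^i\big(1+X\big||y|-1\big|\big)^{-C}\quad(X>1).$$
Thus for $i\le2$ we have $\mathcal I^{(i)}(y)\ll\big||y|-1\big|^{-i-1/4}$ when $|y|\le2$, and $\mathcal I^{(i)}(y)\ll|y|^{\sigma_2-k-i}$ when $|y|\ge2$. The latter bound also justifies the Poisson summation.

Since $q\,\|\,c$, we have $\nu_c(0)=0$. Factoring $t^2-4m^2=(t-2m)(t+2m)$ turns the double sum into
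$$\sum_\pm\sum_{\substack{a,b\ge1\\\pm a\equiv b\,(4)}}\frac{\nu_c(\pm ab)}{(ab)^z}\,\phi_\pm\Big(\frac ab\Big),\qquad\phi_\pm(x)=\Big|\frac{4\sqrt x}{1\mp x}\Big|^{2z}\mathcal I\Big(\frac{1\pm x}{1\mp x}\Big),$$
with $\phi_+(1)=0$.

We have $\phi_\pm(1/x)=\phi_\pm(x)$. For $i\le2$, the bounds above give $(x\partial_x)^i\phi_\pm\ll x^{1/4}$ near $0$, and $(x\partial_x)^i\phi_+\ll|1-x|^{k-1-\sigma_1-i}$ near $1$. As $k\ge4$, the functions $\phi_\pm$ have two integrable derivatives in $\log x$. Hence $\phi_\pm(x)=\int H_\pm(\tau)x^{-i\tau}d\tau$ with $H_\pm(\tau)\ll(1+|\tau|)^{-2}$. For $\sigma_1>1+\sigma_2$ this gives
$$\mathcal R_c=(4\pi)^{s_2-1}c^{-s_2}\sum_\pm\int H_\pm(\tau)\,\mathcal D_c^\pm(z+i\tau,z-i\tau)\,d\tau,\tag{16}$$
where $\mathcal D_c^\pm(z_1,z_2)=\sum_{\pm a\equiv b\,(4)}\nu_c(\pm ab)a^{-z_1}b^{-z_2}$.

### 7.3 The Dirichlet series

For odd $p$, counting square roots gives
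$$\nu_{p^{2h}}(D)=p^h\mathbf 1_{p^{2h}\mid D}-p^{h-1}\mathbf 1_{p^{2h-1}\mid D}\quad(h\ge1),\qquad\nu_{p^{2h+1}}(D)=p^h\mathbf 1_{p^{2h}\mid D}\Big(\frac{D/p^{2h}}p\Big).$$
The function $\mathbf 1_{\pm a\equiv b\,(4)}\nu_{2^j}(\pm ab)$ is $O(2^{j/2})$ and vanishes unless $v_2(ab)\ge j-1$. It depends only on $v_2(a)$, $v_2(b)$ and the odd part of $ab$ modulo $8$. Expanding it in characters modulo $8$ gives
$$\mathcal D_c^\pm(z_1,z_2)=\sum_{\psi\bmod8}E_2\,L(z_1,\chi_{qn}\psi)L(z_2,\chi_{qn}\psi)\prod_{p^h\|r}E_{p,h}.$$

To describe the odd factors, let $X_i=\epsilon p^{-z_i}$, where $\epsilon=\chi_{qn}\psi(p)$ for $p\nmid n$ and $\epsilon=1$ for $p\mid n$. Put $T_i=\sum_{\alpha+\beta=i}X_1^\alpha X_2^\beta$. Then $E_{p,h}=p^hT_{2h}$ if $p\mid n$, and otherwise
$$E_{p,h}=(1-X_1)(1-X_2)\Big(p^h\sum_{i\ge2h}T_i-p^{h-1}\sum_{i\ge2h-1}T_i\Big).$$
All factors $E$ are holomorphic and bounded for $\Re z_i\ge\frac12$. The characters $\chi_{qn}\psi$ are nonprincipal. So by the convexity bound, (16) continues analytically to $\sigma_1=\sigma_2=\frac12+\eta$.

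There $z_{1,2}=\frac12+iv\pm i\tau$, with $v=\Im(u_1-u_2)/2$. We have $E_2\ll j+1$, $E_{p,h}\ll h$, and
$$|E_{p,1}|=|1+2\cos(2\tau\log p)|+O(p^{-1/2})\le2+\cos(2\tau\log p)+O(p^{-1/2}).$$
Comparing Euler products, we obtain
$$\sum_{j,r}(2^jr^2)^{-1/2-\eta}|E_2|\prod_{p^h\|r}|E_{p,h}|\ll\eta^{-2}|\zeta(1+2\eta+2i\tau)|.\tag{17}$$

### 7.4 Conclusion

Insert (16) and (17) into (15) and sum over $n\sim N$. Use $|L_1L_2|\le|L_1|^2+|L_2|^2$ and apply Proposition 7 at $t=v\pm\tau$. The integrals that arise are bounded as follows.

- We have $\int(1+|\tau|)^{-5/4}|\zeta(1+2\eta+2i\tau)|\,d\tau\ll\log(2/\eta)\lesssim1$.
- On $\Re u=\eta$, the function $|\widetilde V(u)|(1+|u|)^{O(1)}$ has integral $O(\eta^{-1})$ and supremum $O(\eta^{-2})$.
- We have $\int_{|t|\le1}\min(\ell,|t|^{-1})^2dt\ll\ell$.

So the moduli with $n\sim N$ contribute
$$\lesssim\min\big(1,(q/N)^{3/4}\big)\Big(\eta^{-5}\ell^3\sqrt{N/q}+\eta^{-2}\Big).$$
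Since $\eta^{-1}=\log(e+q/N)$, the sum over dyadic $N$ is $\ll\mathcal L^3(\log\log q)^C$. This proves the upper bound.

For the first moment, apply Petersson's formula at $(m^2,1)$. The diagonal term is $V(1/q)=\mathcal L+O(1)$. By Weil's bound, the Kloosterman terms contribute $\ll q^{-3/2}\sum_m\sqrt m\,|V(m/q)|\ll1$. The $O_k(1)$ oldforms contribute $O(m^\varepsilon/q)$ to each formula, hence $o(1)$ in total. Thus $\sum^hL(\frac12,\mathrm{sym}^2f)=\mathcal L+O(1)$, and Cauchy–Schwarz gives the non-vanishing statement. ∎
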